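# A syzygy theorem for rings of smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every module over the ring of smooth functions on an $n$-manifold has a flat resolution of length at most $2n+4$, and that some modules have none of length less than $2n$. No finiteness, closedness or continuity is assumed. The upper bound also holds for germs, for Whitney functions and for manifolds with corners. Thus every smooth map has finite Tor-dimension, although projections are in general not flat, and derived fibre products over a manifold of truncated, finitely generated simplicial $C^\infty$-rings are truncated. Along the way we obtain a Nullstellensatz and a uniform Artin–Rees theorem for arbitrary finitely generated ideals of smooth functions.

## 1 Introduction

This paper supplies derived $C^\infty$-geometry with a counterpart of Hilbert's syzygy theorem. In algebraic and analytic geometry, that theorem is the reason why a derived intersection of subspaces of a nonsingular space has only finitely many homotopy groups. The smooth theory has been developed without such a result by Spivak [Spi10], Carchedi–Roytenberg [CR12], Steffens [Ste23] and others. The usual proofs do not apply, because $C^\infty(\mathbb R^n)$ is not coherent and its finitely generated ideals need not be closed.

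**Remark 1.0.1.** Higher categories appear only in Corollary 5.0.2. Elsewhere we use commutative algebra and $L^2$ estimates.

### 1.1 From flatness to syzygies: an introduction

Steffens proves that a pushout of simplicial $C^\infty$-rings along an effective epimorphism is the derived tensor product of the underlying algebras [Ste23, §3.1]. The homotopy groups of derived fibre products are therefore governed by Tor over the abstract rings $C^\infty(\mathbb R^n)$. He establishes Tor-independence for principal ideals and for ideals of flat functions. He also records the open question of whether $C^\infty(\mathbb R^{n+m})$ is flat over $C^\infty(\mathbb R^n)$ [Ste23, §4].

Zeng has recently shown that flatness fails for every $n\ge2$ [Zen26a, Zen26b]. This leaves the question of whether there is any bound at all. To our knowledge, none was known for the flat dimension of $C^\infty(\mathbb R^{n+1})$ over $C^\infty(\mathbb R^n)$, or for that of a general finitely generated ideal. We bound the flat dimension of all modules.

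The *weak dimension* $\operatorname{wdim}R$ of a ring is the largest $i$ for which $\operatorname{Tor}^R_i$ does not vanish identically.

**Theorem 1.1.1.** *For every nonempty manifold $M$ of dimension $n\ge1$,*
$$2n\le \operatorname{wdim}C^\infty(M)\le 2n+4 .$$

We do not determine the exact value within this range. For comparison, Ogneva proved that the homological dimension of $C^\infty(M)$ as a Fréchet algebra is $n$ [Ogn14]. That theory uses completed tensor products and does not see non-closed ideals.

The proof of the upper bound has three steps.

1. *Descent.* Every module is built, in a bounded number of steps, from modules over valuation rings. This reduces the problem to the flat dimension of valuation rings over $C^\infty(M)$.
2. *Roots.* Finitely generated ideals have approximate $q$-th roots, up to an error measured by derivatives. If a valuation changes little under differentiation, this lets us reach it by blow-ups whose denominators are small. It then has bounded flat dimension up to small torsion.
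3. *Transport.* A module with a flat connection does not distinguish a valuation from a generic infinitesimal translate of it, and such a translate does change little under differentiation. Every module has a finite right resolution by modules with flat connection.

Several of the tools have a history.

- Step 1 uses the splitting of the structure sheaf along blow-ups [Kov00] and a descent argument in the style of Mathew [Mat16]. Ma, McDonald, R.G. and Schwede [MMRS25] use such splittings to prove Briançon–Skoda theorems and the uniform bounds of Huneke [Hun92] for Noetherian rings. Our auxiliary ring $\mathcal G$ is a variant of Colombeau's algebra [Col84].
- Step 2 is a smooth analogue of Demailly's approximation theorem and of subadditivity for multiplier ideals [Dem92, DEL00]. It rests on Fefferman's finiteness theorem [Fef05].
- Step 3 uses Grothendieck's view of connections as crystals.

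Steps 2 and 3 take over the role that Frobenius plays in the theorem of Bhatt–Scholze on the global dimension of perfect rings [BS17].

### 1.2 Overview of contents

**Section 2.** We construct a set of valuation rings along which annihilation statements descend with uniform exponents. We then apply this to Koszul complexes and to iterated blow-ups.

**Section 3.** We construct approximate roots. Later sections use only the statement of Theorem 3.0.1.

**Section 4.** We prove the upper bound.

**Section 5.** We draw consequences for Whitney functions, derived fibre products and global dimension.

**Appendix A.** We prove the lower bound.

### Notation, conventions and preliminaries

- Manifolds are Hausdorff and second countable. Grading is homological, and $\otimes^L$ without a subscript is taken over the ring $A$ defined below.
- We put $\mathbb T=\mathbb R^n/2\pi\mathbb Z^n$ and $A=C^\infty(\mathbb T,\mathbb R)$. Points of $\mathbb C^n/2\pi\mathbb Z^n$ are written $z=x+iy$, and $\mathbb B(z,t)$ is an open complex ball.
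- $T^K_xu$ is the Taylor polynomial of order $K$ of $u$ at a real point $x$, viewed as a function on $\mathbb C^n$.
- Every $u\in A$ has an *almost analytic extension* $\tilde u$. This is a smooth periodic function with $\tilde u(\bar z)=\overline{\tilde u(z)}$ and $|\tilde u(z)-T^K_xu(z)|\le C_K|z-x|^{K+1}$ for all $K$, all real $x$ and $|z-x|\le4$.
- Over a valuation ring, torsion-free modules are flat, the weak dimension is at most $1$, and proper radical ideals are prime.
- A *real valuation* on $A$ is a homomorphism $A\to V$, where $V$ is the ring of a valuation $v$ with values in $\mathbb R\cup\{\infty\}$. For a finitely generated ideal $I$, $v(I)$ is the least value of $v$ on $I$.
- $C$ and $c$ denote positive constants that may change from line to line.

## 2 Descent along valuation rings

The goal of this section is the following theorem, which we prove in Subsection 2.1.

**Theorem 2.0.1.** *There is a set of valuation rings $W$ over $A$, called* test rings, *with the following properties. In (2) and (3), $X$ is an object of the derived category $\mathbf D(A)$ and $e$ is an endomorphism of $X$.*

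1. *Let $u,f_1,\dots,f_m\in A$. Suppose that for every $N$ there is $C_N$ with*
$$|\tilde u(z)|\le C_N\Big(\sum_s|\tilde f_s(z)|+|y|^N\Big)\qquad(|y|\le1).\tag{2.1}$$
*Then $u\in(f_1,\dots,f_m)W$ for every test ring $W$.*

2. *Suppose $e$ kills $H_j(X\otimes^LW)$ for all test rings $W$ and all $i<j\le i+n+1$. Then $e^{2n+1}$ kills every class in $H_i(X)$ that vanishes in all $H_i(X\otimes^LW)$. In particular, if $e$ also kills all $H_i(X\otimes^LW)$, then $e^{2n+2}$ kills $H_i(X)$.*

3. *Suppose $e$ kills $H_j(X\otimes^LN)$ whenever $N$ is a module over a test ring and $|j-i|\le n+1$. Then $e^{4(n+1)^2}$ kills $H_i(X\otimes^LE)$ for every $A$-module $E$.*

### 2.1 Test rings

**Construction 2.1.1.** A sequence of numbers indexed by $j\ge2$ is *moderate* if it is $O(j^C)$ for some $C$. It is *negligible* if it is $O(j^{-N})$ for all $N$.

Let $\mathcal B$ be the ring of sequences $u=(u_j)$ of complex trigonometric polynomials whose degrees and sup norms on $\mathbb T$ are moderate. Let $\mathcal N$ be the ideal of sequences with negligible sup norms. It is the directed union of the ideals $\epsilon\mathcal B$, where $\epsilon$ runs over the positive negligible sequences of numbers.

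Put $\mathcal G=\mathcal B/\mathcal N$. Taking Fourier partial sums defines a ring homomorphism $A\otimes\mathbb C\to\mathcal G$. The shift $(\sigma u)_j=u_{j+1}$ is an $A$-linear endomorphism of $\mathcal G$.

**Lemma 2.1.2.** *The sequence $0\to A\otimes\mathbb C\to\mathcal G\xrightarrow{\sigma-1}\mathcal G\to0$ is exact.*

*Proof.* By Bernstein's inequality, an element of $\mathcal N$ is negligible in every $C^k$ norm. So if $(\sigma-1)u\in\mathcal N$, the $u_j$ converge to a smooth function $f$, and $u_j-f$ is negligible. This identifies the kernel. Taking partial sums of a sequence proves surjectivity. ∎

**Construction 2.1.3.** Let $\Omega_{j,k}$ be the tube $\{|y|<j^{-k}\}$. Consider sequences $(\alpha_j)$, where $\alpha_j$ is a $(0,q)$-form on $\Omega_{j,k}$ and the $L^2$ norms of $\alpha_j$ and $\bar\partial\alpha_j$ are moderate. Let $\mathcal L^q$ be the colimit over $k$ of the spaces of such sequences.

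An element of $\mathcal B$ has moderate sup norms on $\Omega_{j,k}$ once $k$ is large. Hence $\mathcal L^\bullet$ is a complex of $\mathcal B$-modules, which we place in degrees $0,\dots,-n$. The subcomplex $\mathcal N\mathcal L^\bullet$ consists of the sequences whose norms are negligible for some $k$.

Call $g\in\mathcal B$ *regular* if no $g_j$ is the zero polynomial. Let $\mathcal A^q$ be the $\mathcal B$-span of the sequences
$$\chi_1(h_1)\cdots\chi_p(h_p)\;\bar\partial\chi_{p+1}(h_{p+1})\wedge\dots\wedge\bar\partial\chi_{p+q}(h_{p+q}),\qquad p\ge0.\tag{2.2}$$
Here $\chi_s\in C^\infty(\mathbb P^1(\mathbb C))$, and each $h_s$ is a quotient of an element of $\mathcal B$ by a regular one. The forms are computed off the zero sets of the denominators. As in $\mathcal L^q$, we identify sequences that agree almost everywhere on the tubes $\Omega_{j,k}$ for some $k$.

Then $\mathcal S=\mathcal A^0$ is a ring and each $\mathcal A^q$ is an $\mathcal S$-module. Put $\bar{\mathcal A}^q=\mathcal A^q/\mathcal N\mathcal A^q$.

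**Lemma 2.1.4.** *$\mathcal A^\bullet$ is a subcomplex of $\mathcal L^\bullet$, and $\mathcal G\to\bar{\mathcal A}^\bullet$ has a retraction in $\mathbf D(\mathcal G)$.*

*Proof.* Use the coordinates $e^{iz}\in\mathbb C^n\subset\mathbb P^n$. Let $\omega$ and $\beta$ be the normalized Fubini–Study forms of $\mathbb P^1$ and $\mathbb P^n$. The squared $L^2$ norm of the $j$-th term of (2.2) is at most a constant times
$$\int h_{p+1,j}^*\omega\wedge\dots\wedge h_{p+q,j}^*\omega\wedge\beta^{n-q}.$$
This integral is the average number of isolated solutions of $h_{p+1,j}=c_1,\dots,h_{p+q,j}=c_q$ on a $q$-dimensional linear subspace. By Bézout's theorem it is moderate.

Off an analytic set, $\bar\partial$ of (2.2) is a sum of forms of the same type. An equation $\bar\partial\alpha=\alpha'$ between $L^2$ forms extends across a proper analytic subset [Dem, Ch. VIII, §7]. This proves the first claim.

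For the second claim it suffices to show that $\mathcal G\to\mathcal L^\bullet/\mathcal N\mathcal L^\bullet$ is a quasi-isomorphism. The tubes are pseudoconvex, and Hörmander's theorem [Hör65] solves $\bar\partial$ on them with a uniform constant. So $\mathcal L^\bullet$ and $\mathcal N\mathcal L^\bullet$ are exact in form degrees $q>0$.

Let $u_j$ be holomorphic on $\Omega_{j,k}$ with moderate $L^2$ norms. The mean value inequality gives moderate sup norms on $\Omega_{j,k+1}$, so the Fourier coefficients are $O(j^Ce^{-|\nu|j^{-k-1}})$. Hence $u_j$ differs negligibly on $\Omega_{j,k+2}$ from its partial sum of degree $j^{k+2}$. The mean value inequality also shows that $\mathcal B\cap\mathcal N\mathcal L^0=\mathcal N$. ∎

**Lemma 2.1.5.** *For each maximal ideal $\mathfrak m\supset\mathcal N$ of $\mathcal S$ there is a valuation ring $W$ over $\mathcal G$ such that $\mathcal G\to\bar{\mathcal A}^0_{\mathfrak m}$ factors through $W$ and every $\bar{\mathcal A}^q_{\mathfrak m}$ is a flat $W$-module.*

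*Proof.* For each set of indices $j$, either its indicator function or that of its complement is a unit at $\mathfrak m$. So an element of $\mathcal B$ either vanishes in $\mathcal S_{\mathfrak m}$ or has the same image there as a regular element. Regular elements act injectively on $\mathcal A^q$. Hence the image of $\mathcal B$ in $\mathcal S_{\mathfrak m}$ is a domain, and the $\mathcal A^q_{\mathfrak m}$ are torsion-free over it. Let $L$ be its fraction field, and put $V=L\cap\mathcal S_{\mathfrak m}$ inside $L\otimes\mathcal S_{\mathfrak m}$.

Fix $\chi\in C^\infty(\mathbb P^1)$ equal to $1$ on the closed unit disc and to $0$ near $\infty$. The functions $\zeta\chi(\zeta)$ and $(1-\chi(\zeta))/\zeta$ are smooth on $\mathbb P^1$. Therefore $h\in V$ if $\chi(h)$ is a unit at $\mathfrak m$, and $1/h\in V$ if $1-\chi(h)$ is a unit. One of these two always holds. So $V$ is a valuation ring, and the torsion-free $V$-modules $\mathcal A^q_{\mathfrak m}$ are flat.

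The ideal $\mathcal NV$ is proper. It is radical, because the square root of a negligible sequence is negligible. Take $W=V/\mathcal NV$. ∎

These rings $W$ are the test rings.

*Proof of Theorem 2.0.1.* (1) Let $u_j$ and $f_{s,j}$ be the Fourier partial sums. Each of their derivatives is bounded on $\Omega_{j,1}$, uniformly in $j$. By Taylor's formula they differ negligibly from $\tilde u$ and $\tilde f_s$ there. Replace any $f_{s,j}$ that is zero by $e^{-j}$.

Since $C_N\le j$ for large $j$, there is a positive negligible $\epsilon$ with $|u_j|\le j\sum_s|f_{s,j}|+\epsilon_j$ on $\Omega_{j,1}$. Put $g_0=(m+1)\epsilon$ and $g_s=((m+1)jf_{s,j})_j$. Then $|u|\le\max_s|g_s|$, so $\prod_s(1-\chi(u/g_s))=0$ in $\mathcal S$. Hence some $\chi(u/g_s)$ is a unit at $\mathfrak m$, which gives $u\in g_sV$. As $g_0=0$ in $W$, the claim follows.

(2) By Lemma 2.1.5, the localization of $H_j(X\otimes^L\bar{\mathcal A}^q)$ at $\mathfrak m$ is $H_j(X\otimes^LW)\otimes_W\bar{\mathcal A}^q_{\mathfrak m}$. So $e$ kills $H_j(X\otimes^L\bar{\mathcal A}^q)$ for $i<j\le i+n+1$. Also, a class $\xi$ as in the statement vanishes in $H_i(X\otimes^L\bar{\mathcal A}^0)$.

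Filter $\bar{\mathcal A}^\bullet$ by form degree and use Lemma 2.1.4. We find that $e^n\xi$ vanishes in $H_i(X\otimes^L\mathcal G)$, and that $e^{n+1}$ kills $H_{i+1}(X\otimes^L\mathcal G)$. Lemma 2.1.2 now gives $e^{2n+1}\xi=0$.

(3) We use the following observation.

$(*)$ Suppose a ring $R$ is a retract in $\mathbf D(R)$ of a complex $C^0\to\dots\to C^c$ placed in degrees $0,\dots,-c$. Then every $R$-module $E$ is a retract of a complex having a finite filtration with graded pieces $\operatorname{Tor}_p^R(E,C^q)[p-q]$, for $0\le p,q\le c$.

To see this, let $P$ be a free resolution of $E$. Then $E$ is a retract of the total complex of $P\otimes C^\bullet$. The truncations $\tau_{\ge c+1}(P\otimes C^q)$ form a subcomplex lying in total degrees $\ge1$. The retraction vanishes on this subcomplex, so it factors through the quotient. The quotient has the stated filtration.

By localization, the hypothesis of (3) holds for all $\bar{\mathcal A}^0$-modules $N$. Apply $(*)$ to $\mathcal G\to\bar{\mathcal A}^\bullet$. It shows that $e^{(n+1)^2}$ kills $H_j(X\otimes^LN)$ for all $\mathcal G$-modules $N$ and $|j-i|\le1$. Then apply $(*)$ to $A$ and the complex $\mathcal G\to\mathcal G$ of Lemma 2.1.2. ∎

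### 2.2 Uniform bounds for finitely generated ideals

Write $\operatorname{Kos}(g)$ for the Koszul complex of a finite sequence $g$, and $g^t$ for the sequence of $t$-th powers.

**Corollary 2.2.1 (Nullstellensatz).** *Let $I=(f_1,\dots,f_m)\subset A$. If $u\in IW$ for all test rings $W$, then $u^{2n+2}\in I$. Consequently $u\in\sqrt I$ if and only if some power of $u$ satisfies (2.1).*

*Proof.* Multiplication by $u$ kills the homology of $\operatorname{Kos}(f)\otimes W$. Apply Theorem 2.0.1(2). For the last statement, use Theorem 2.0.1(1) and note that elements of $I$ satisfy (2.1). ∎

**Proposition 2.2.2 (Uniform Artin–Rees).** *Put $N_0=3^{4(n+1)^2}$, and let $g$ be any finite sequence in $A$.*

1. *If $u\in(g)^{N_0}W$ for all test rings $W$, then $u\in(g)$.*
2. *The transition map $\operatorname{Kos}(g^{N_0})\to\operatorname{Kos}(g)$ is zero on $H_j$ for $j\ge1$.*
3. *It is zero on $H_j(-\otimes E)$ for $j\ge n+3$ and every $A$-module $E$.*

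*Proof.* Let $N$ be a module over a test ring $W$. We claim that $\operatorname{Kos}(g^3)\otimes N\to\operatorname{Kos}(g)\otimes N$ is zero on $H_j$ for $j\ge2$, and also for $j=1$ if $N=W$.

This is clear if $g$ vanishes in $W$. Otherwise write $g=d\gamma$, with $d\in W$ and $\gamma$ unimodular. The transition map in degree $j$ is $d^{2j}\tau$, where $\tau$ is the transition map between the contractible complexes $\operatorname{Kos}(\gamma^3)$ and $\operatorname{Kos}(\gamma)$. If $\zeta$ is a cycle of degree $j\geq1$, then $d^3\zeta=\partial_{\gamma^3}w$ for some $w$. For $j\ge2$ its image is therefore $\partial_g(d^{2j-4}\tau w)$. If $N=W$, then already $\zeta=\partial_{\gamma^3}w$, and its image is $\partial_g(d^{2j-1}\tau w)$. This proves the claim.

Now let $X=\bigoplus_{t\ge0}\operatorname{Kos}(g^{3^t})$. Let $e$ be given by the transition maps on the summands with $t\geq1$, and by zero on the summand with $t=0$. Parts (1) and (2) follow from Theorem 2.0.1(2), since $(g)^{N_0}W=(g^{N_0})W$. Part (3) follows from Theorem 2.0.1(3). ∎

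### 2.3 Charts

We next show that an iterated blow-up of $A$ has bounded flat dimension, up to torsion controlled by its denominators.

**Definition 2.3.1.** A *chart* is a pair $(B,e)$, where $B$ is an $A$-subalgebra of some $A[1/g]$ and $e\in B$ is invertible in $A[1/g]$.

For a test ring $W$, let $B_W$ be the image of $B\otimes_AW$ in $W[1/g]$. It is either zero or a valuation ring flat over $W$. Let $\Phi_W(B)$ be the fibre of $B\otimes^LW\to B_W$. This is a connective complex of $B$-modules.

A complex is *$e$-small with exponents $(C_j)$* if $e^{C_j}$ kills its $j$-th homology for each $j$. The chart is *controlled* if all the $\Phi_W(B)$ are $e$-small with the same exponents.

The chart $(A,1)$ is controlled. Smallness passes to cones. It also passes from a connective complex to its derived tensor product with any connective complex, because only $j+1$ terms of the spectral sequence contribute in degree $j$.

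**Proposition 2.3.2.** *Let $(B,e)$ be a controlled chart in $A[1/g]$. The following hold, with exponents that depend only on $n$, the homological degree, and the exponents of $(B,e)$.*

1. *There is $C$ such that $e^Cu\in B$ for every $u\in A[1/g]$ whose image lies in $B_W$ for all $W$.*
2. *Let $u_0,\dots,u_m$ be such elements. Let $B'\subset A[1/g][1/u_0]$ be generated by $B$ and the $u_s/u_0$. Then $(B',e^{C+1}u_0)$ is a controlled chart.*
3. *For each $i\ge n+2$, a power of $e$ kills $\operatorname{Tor}^A_i(B,E)$ for all $A$-modules $E$.*

*Proof.* (1) Put $X=A[1/g]/B$. Then $H_0(X\otimes^LW)=W[1/g]/B_W$, and $H_j(X\otimes^LW)=H_{j-1}(\Phi_W(B))$ for $j\ge1$. Apply Theorem 2.0.1(2) to a power of $e$ and the class of $u$.

(2) Put $b_s=e^{C+1}u_s\in B$ and $b=b_0$. Then $e$ divides $b$ in $B$. Let $\widetilde B$ be the Koszul complex of the elements $bt_s-b_s$ $(1\le s\le m)$ over the polynomial ring $B[t_1,\dots,t_m]$. It maps onto $B'$. We claim:

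$(*)$ The fibre $\widetilde\Phi_W$ of $\widetilde B\otimes^LW\to B'_W$ is $b$-small.

The map factors through $\widetilde B\otimes_BB_W$. The first factor has fibre $\widetilde B\otimes_B\Phi_W(B)$, which is $e$-small. We show that $b$ kills the homology of the fibre of the second factor. This is trivial if $b=0$ in $B_W$.

Otherwise write $b_s=d\gamma_s$ in $B_W$, with $\gamma$ unimodular. The sequence $\gamma_0t_s-\gamma_s$ is Koszul-regular with quotient $B'_W$. This is clear if $\gamma_0$ is a unit. If instead $\gamma_1$, say, is a unit, then the first element is a nonzerodivisor whose vanishing inverts $\gamma_0$, and the others eliminate the remaining variables. Multiplying an exact Koszul differential by the nonzerodivisor $d$ only creates homology killed by $d$, and $d$ divides $b$. This proves $(*)$.

Let $\Phi$ be the fibre of $\widetilde B\to B'$, and let $X$ be the cone of $\widetilde B\to A[1/g][1/u_0]$. For $j\ge1$,
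$$H_j(X)=H_{j-1}(\Phi),\qquad H_j(X\otimes^LW)=H_{j-1}(\widetilde\Phi_W).$$
By $(*)$ and Theorem 2.0.1(2), the connective complex $\Phi$ is $b$-small. Hence so is $\Phi\otimes^LW$. The fibre sequence $\Phi\otimes^LW\to\widetilde\Phi_W\to\Phi_W(B')$ finishes the proof of (2).

(3) Let $N$ be a $W$-module. Since $B_W$ is flat over $W$, the homology of $B\otimes^LN$ in nonzero degrees is that of $\Phi_W(B)\otimes_W^LN$, which is $e$-small. Apply Theorem 2.0.1(3). ∎

**Corollary 2.3.3.** *Let $I\subset A$ be finitely generated, and suppose $u\in IW$ for all test rings $W$. Then $v(u)\ge v(I)$ for every real valuation $v$.*

*Proof.* If $v(I)=\infty$, use Corollary 2.2.1. Otherwise choose $f\in I$ with $v(f)=v(I)$. The chart $(A[I/f],f)$ is controlled by Proposition 2.3.2(2), and it maps into $V$. By Proposition 2.3.2(1), it contains $f^C(u/f)^N$ for all $N$, with $C$ independent of $N$. Let $N\to\infty$. ∎

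## 3 Digression: approximate roots of ideals

In this section we construct, for a given ideal $I$, an ideal $J$ with two properties. Its $q$-th power dominates $I$, and it vanishes to order about $a/q$ wherever $I$ vanishes to order $a$.

**Theorem 3.0.1.** *There is an integer $c_0$, depending only on $n$, with the following property. Let $I\subset A$ be generated by a finite family $(f_s)$. Let $k,q\ge1$ be integers, and put $a=q(k+c_0)$. Then there is a finitely generated ideal $J\subset A$ such that:*

1. *$IW\subset J^qW$ for every test ring $W$;*
2. *every real valuation $v$ on $A$ satisfies*
$$v(J)\ge k\min_{s,\ |\alpha|<a}\frac{v(\partial^\alpha f_s)}{a-|\alpha|}.$$

Constants in this section may depend on the $f_s$ and on $a$.

### 3.1 Weighted spaces of smooth functions

Put $Q=a!$. Let $h=(h_l)$ be the family of functions $(\partial^\alpha f_s)^{Q/(a-|\alpha|)}$ with $|\alpha|<a$. It generates Hironaka's coefficient ideal. Extend each $h_l$ by the corresponding power of an almost analytic extension of $\partial^\alpha f_s$, and put $\mu=|\tilde h|^{1/Q}$.

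**Lemma 3.1.1.** *For every $N$ we have $\mu(z')\le C_N\big(\mu(z)+|z-z'|+|y|^N\big)$ whenever $|y|\le1$ and $|z-z'|\le1$.*

*Proof.* Let $\rho$ be the expression in brackets, and put $p=T_x^{(N+1)a}f_s$. For $|\alpha|<a$, the polynomial $\partial^\alpha p$ differs from the extension of $\partial^\alpha f_s$ by $O(\rho^a)$ at both $z$ and $z'$. So $|\partial^\alpha p(z)|\le C\rho^{a-|\alpha|}$ for these $\alpha$, while the higher derivatives of $p$ are bounded. Taylor expansion at $z$ gives the same bounds at $z'$. ∎

**Definition 3.1.2.** For an integer $K\ge1$ and a real $\kappa>0$, let $H^K_\kappa$ be the Banach space of real functions $u\in C^{K,1}(\mathbb T)$ for which
$$\|u\|_{K,\kappa}=\|u\|_{C^{K,1}}+\sup_{x\in\mathbb T,\ 0<t\le1}\Big\|\frac{T^K_xu}{\mu^\kappa+t^{K+1}}\Big\|_{L^2(\mathbb B(x,t))}$$
is finite. Let $H_\kappa=\bigcap_KH_\kappa^K$. This is a Fréchet space contained in $A$.

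Higher Taylor terms are $O(t^{K+1})$ on $\mathbb B(x,t)$. So $H^{K'}_{\kappa'}\subset H^K_\kappa$ continuously whenever $K'\ge K$ and $\kappa'\ge\kappa$. For $0<\epsilon\le1$ and $0<\rho\le1$ we also have
$$\|u\|_{K,\kappa}\le C\big(\rho^\epsilon\|u\|_{K+1,\kappa+\epsilon}+\rho^{-K-1-\kappa}\|u\|_{C^{K+1}}\big).\tag{3.1}$$
Indeed, where $\mu\le\rho$ and $t\le\rho$ we have $\mu^{\kappa+\epsilon}+t^{K+2}\le\rho^\epsilon(\mu^\kappa+t^{K+1})$. Elsewhere $\mu^\kappa+t^{K+1}\ge\rho^{K+1+\kappa}$.

**Lemma 3.1.3.** *If $g\in H_\kappa$ and $\kappa>n$, then $|\tilde g(z)|\le C_N(\mu(z)+|y|^N)^{\kappa-n}$ for all $N$ and $|y|\le1$.*

*Proof.* We may assume that $\mu(z)+|y|^N$ is small. Let $\rho$ be any larger small number. Put $t=2\rho^{1/N}$ and choose $K\ge N\kappa$. Then $\mathbb B(z,\rho)\subset\mathbb B(x,t)$, and $\mu\le C\rho$ on $\mathbb B(z,\rho)$ by Lemma 3.1.1. The mean value inequality gives $|T^K_xg(z)|\le C\rho^{\kappa-n}$. Finally, $|\tilde g(z)-T^K_xg(z)|\le C\rho^\kappa$. ∎

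### 3.2 Correcting approximate solutions

We need three known results.

**Fact 3.2.1** ([Hör65, Dem82, OT87]). *Let $\Omega\subset\mathbb C^n$ be a ball of radius at most $1$, and let $\varphi$ be plurisubharmonic on $\Omega$.*

1. *Let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form with $i\bar\alpha\wedge\alpha\le H\,i\partial\bar\partial\varphi$, where $H\ge0$ is locally bounded. Then $\bar\partial u=\alpha$ has a solution with $\int|u|^2e^{-\varphi}\le\int He^{-\varphi}$.*
2. *For each $z_0\in\Omega$ there is a holomorphic $P$ with $P(z_0)=e^{\varphi(z_0)/2}$ and $\int|P|^2e^{-\varphi}\le C(n)$.*

Write $\odot$ for the product of $\ell$-jets at $x\in\mathbb R^n$. A closed, convex, symmetric set $\sigma$ of real $\ell$-jets at $x$ is *Whitney convex with constant $C_0$* if the following holds. Whenever $R\in\sigma$, $0<\eta\le1$, and
$$|\partial^\beta R(x)|\le\eta^{\ell+1-|\beta|},\qquad|\partial^\beta R'(x)|\le\eta^{-|\beta|}\qquad(|\beta|\le\ell),$$
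we have $R\odot R'\in C_0\sigma$.

**Fact 3.2.2** (Fefferman [Fef05], for the modulus $\omega(t)=t$). *There is $k^\#=k^\#(\ell,n)$ with the following property. For each $x$ in a set $\Sigma\subset\mathbb R^n$, let $R_x$ be an $\ell$-jet at $x$, and let $\sigma(x)$ be Whitney convex with constant $C_0$.*

*Suppose that for each $S\subset\Sigma$ with at most $k^\#$ points there is $F_S$ with $\|F_S\|_{C^{\ell,1}(\mathbb R^n)}\le1$ and $T^\ell_xF_S-R_x\in\sigma(x)$ for $x\in S$. Then there is $F$ with $\|F\|_{C^{\ell,1}(\mathbb R^n)}\le C_1$ and $T^\ell_xF-R_x\in C_1\sigma(x)$ for all $x\in\Sigma$. The constant $C_1$ depends only on $\ell$, $n$ and $C_0$.*

Call a holomorphic function *symmetric* if $P(\bar z)=\overline{P(z)}$. The next lemma uses curvature as in Skoda's division theorem [Sko72].

**Lemma 3.2.3.** *Let $\Omega$ be a ball of radius at most $1$ with real centre. Let $p$ be a finite family of real polynomials, and put $\nu=|p|^{1/Q}$. Let $\kappa>0$ and $0<\epsilon,\delta\le1$. Suppose $P$ is symmetric and $\|P/(\nu+\delta)^{\kappa+\epsilon}\|_{L^2(\Omega)}\le1$. Then there is a symmetric holomorphic $P'$ with*
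$$\|P'/\nu^\kappa\|_{L^2(\Omega)}\le C,\qquad\|P-P'\|_{L^2(\Omega)}\le C\delta^{\epsilon/2},$$
*where $C$ depends only on $\kappa$, $\epsilon$ and an upper bound for $\nu$.*

*Proof.* If $p=0$, take $P'=0$ and read $0/0$ as $0$. Otherwise put
$$\psi=\log\nu,\qquad\varphi=2\kappa\psi+\tfrac\epsilon2\log(\nu^2+\delta^2).$$
Let $\chi=\chi_0(\psi-\log\delta)$, where $\chi_0$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\log2,\infty)$.

The form $P\bar\partial\chi$ is supported where $\delta\le\nu\le2\delta$. On that set, $i\partial\bar\partial\varphi\ge c\,i\partial\psi\wedge\bar\partial\psi$. Fact 3.2.1(1) gives $u$ with $\bar\partial u=P\bar\partial\chi$ and
$$\int|u|^2\nu^{-2\kappa}\le C\delta^{-2\kappa-\epsilon}\int_{\nu\le2\delta}|P|^2\le C\delta^\epsilon.$$
The function $\chi P-u$ is holomorphic and satisfies both estimates. Symmetrize it. ∎

**Proposition 3.2.4.** *Fix $\kappa>0$, $0<\epsilon\le1$, and integers $N$ and $\ell\ge K\ge1$. Put $D=3K+n+2$. Suppose given:*

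- *numbers $0<r\le1/4$ and $r^N\le\delta\le1$;*
- *a smooth real function $\phi$, supported in the open real ball $\Sigma$ with centre $x_0$ and radius $r$, with $\|\phi\|_{C^{K,1}}\le Cr^{-K-1}$;*
- *a symmetric holomorphic $P$ on $\Omega=\mathbb B(x_0,4r)$ with $\|P/(\mu+\delta)^{\kappa+\epsilon}\|_{L^2(\Omega)}\le C$.*

*Then there is $w\in H^\ell_\kappa$ with*
$$\|w\|_{K,\kappa}\le C'r^{-D},\qquad\|w-\phi P\|_{C^{K,1}}\le C'r^{-D}\delta^{\epsilon/2},$$
*where $C'$ is independent of $r,\delta,x_0,\phi$ and $P$.*

The point is that $D$ does not depend on $\ell$ or $N$.

*Proof.* Put $\theta=r^{-n}\delta^{\epsilon/2}$. For $x\in\Sigma$, let $\sigma(x)$ be the set of real polynomials $R$ of degree at most $\ell$ such that
$$\Big\|\frac{R}{\mu^\kappa+(t/r)^{\ell+1}}\Big\|_{L^2(\mathbb B(x,t))}\le1\qquad\text{for all }0<t\le r.$$
The ball $\mathbb B(x,t)$ has volume $ct^{2n}$. So a numerator of size $O(r^{-n}(t/r)^{\ell+1})$ contributes only $O(1)$ to this norm. We apply Fact 3.2.2 in the coordinate $(x-x_0)/r$, to the sets $\theta^{-1}\sigma(x)$ and the jets $-\theta^{-1}T_x^\ell P$.

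*Whitney convexity.* Let $R,R',\eta$ be as in the definition, in the rescaled coordinate, and put $\rho=|z-x|/r$. If $\rho\le\eta$, then $|R'(z)|\le C$ and $|R\odot R'-RR'|(z)\le C\rho^{\ell+1}$. If $\rho\ge\eta$, then $|R\odot R'|(z)\le C\rho^{\ell+1}$. In both cases
$$|R\odot R'|\le C\big(|R|+(t/r)^{\ell+1}\big)\quad\text{on }\mathbb B(x,t).$$
Since $\theta\le r^{-n}$, the sets $\theta^{-1}\sigma(x)$ are Whitney convex with a uniform constant.

*Finite subsets.* Let $S\subset\Sigma$ have at most $k^\#$ points. Fix an integer $\omega\ge Q\max(N,(\ell+1)/\kappa)$. There is a family $p$ of real polynomials with the same $\omega$-jets as $h$ at the points of $S\cup\{x_0\}$, whose degrees and coefficients are bounded independently of $S$. To obtain it, use Hermite interpolation in each variable, taking as nodes the coordinates of these points, each repeated $\omega+1$ times. The coefficients in Newton's form are divided differences, so they are bounded by derivatives of $h$.

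Put $\nu=|p|^{1/Q}$. Then $|\nu(z)-\mu(z)|\le C|z-x|^{\omega/Q}$ on $\Omega$ for each $x\in S\cup\{x_0\}$. Hence
$$\mu+\delta\le C(\nu+\delta)\ \text{ on }\Omega,\qquad\nu^\kappa\le C(\mu^\kappa+t^{\ell+1})\ \text{ on }\mathbb B(x,t)\quad(x\in S,\ t\le r).$$
By the first inequality, Lemma 3.2.3 applies to $P$ and gives a function $P_S$. On $\mathbb B(x_0,3r)$ we have $|P_S|\le Cr^{-n}$ and $|P_S-P|\le C\theta$.

Cauchy's estimates give $|P_S-T_x^\ell P_S|\le Cr^{-n}(t/r)^{\ell+1}$ on $\mathbb B(x,t)$. With the second inequality, this shows that $T^\ell_xP_S\in C\sigma(x)$ for $x\in S$. So $\theta^{-1}(P_S-P)$, multiplied by a fixed cutoff in the rescaled coordinate, satisfies the hypothesis of Fact 3.2.2 up to a constant factor.

*Conclusion.* We obtain $F$, bounded in $C^{\ell,1}$ in the rescaled coordinate, such that $u=P+\theta F$ satisfies $T^\ell_xu\in C\sigma(x)$ for all $x\in\Sigma$. The derivatives of $u$ of order $j\le\ell+1$ are $O(r^{-n-j})$ on $\Sigma$.

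Let $j\in\{K,\ell\}$ and $x\in\Sigma$. It follows that
$$\Big\|\frac{T_x^ju}{\mu^\kappa+t^{j+1}}\Big\|_{L^2(\mathbb B(x,t))}\le Cr^{-n-2j-1}\qquad(0<t\le1).$$
For $t\le r$ this comes from membership in $C\sigma(x)$. For $t\ge r$ it comes from the bound on the derivatives.

Put $w=\phi u$. By the Leibniz rule, $\|w\|_{j,\kappa}\le C\|\phi\|_{C^{j,1}}r^{-n-2j-1}$. This gives $w\in H^\ell_\kappa$ and the first estimate. Also $\|w-\phi P\|_{C^{K,1}}=\theta\|\phi F\|_{C^{K,1}}\le C\theta r^{-2K-2}$, which gives the second. ∎

**Proposition 3.2.5.** *For all $K$ and $\kappa$ there is $K'>K$ such that every element of $H^{K'}_{\kappa+1}$ is a $\|\cdot\|_{K,\kappa}$-limit of elements of $H_\kappa$.*

*Proof.* We first prove the following.

$(*)$ Given $K,\kappa$ and $0<\epsilon\le1$, there is $K'>K$ such that, for every $\ell$, each $u\in H^{K'}_{\kappa+2\epsilon}$ is a $\|\cdot\|_{K,\kappa}$-limit of elements of $H^\ell_{\kappa+\epsilon}$.

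Choose a partition of unity $(\phi_\iota)$ at a small scale $r$, with $O(r^{-n})$ terms and centres $x_\iota$. Put $P_\iota=T^{K'}_{x_\iota}u$, and define $\delta$ by $\delta^{\kappa+2\epsilon}=r^{K'+1}$. Proposition 3.2.4 applies to each pair $(\phi_\iota,P_\iota)$, with $K+1$ and $\kappa+\epsilon$ in place of $K$ and $\kappa$. The sum $w\in H^\ell_{\kappa+\epsilon}$ of the resulting functions satisfies
$$\|w-u\|_{K+1,\kappa+\epsilon}\le Cr^{-D-n},\qquad\|w-u\|_{C^{K+1}}\le C\big(r^{-D-n}\delta^{\epsilon/2}+r^{K'-K}\big),$$
where $D$ depends only on $K$ and $n$. Apply (3.1) with $\rho=r^{(D+n+1)/\epsilon}$. If $K'$ is large enough, then $\|w-u\|_{K,\kappa}\to0$ as $r\to0$. This proves $(*)$.

Let $K_i'$ be the integer given by $(*)$ for $(K+i,\kappa,2^{-i-1})$. Fix $\eta>0$ and start from $u_0\in H^{K_0'}_{\kappa+1}$. Choose successively $u_{i+1}\in H^{K'_{i+1}}_{\kappa+2^{-i-1}}$ with $\|u_{i+1}-u_i\|_{j,\kappa}\le2^{-i}\eta$ for all $j\le K+i$. The limit lies in $H_\kappa$, and its distance from $u_0$ in $\|\cdot\|_{K,\kappa}$ is at most $2\eta$. ∎

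### 3.3 The proof of Theorem 3.0.1

Put $c_2=2n(n+2)+5$, $c_0=n+c_2+1$ and $\kappa=k+n$. For $N\ge1$, put $L=2N(\kappa+c_2)$ and $g^{[N]}(z)=T^L_xg(z)$, where $x=\operatorname{Re}z$. For $\lambda\in\{1/2,1/4,\dots\}$, put
$$Z(N,\lambda)=\{z:\ \lambda\le\mu(z)\le2\lambda,\ |y|^N\le\lambda\}.$$

**Lemma 3.3.1.** *Fix $N$ and $K\ge L$. For all sufficiently small $\lambda$ and every $z_0\in Z(N,\lambda)$, there is $g\in H_\kappa$ such that $\|g\|_{j,\kappa}\le1$ for $j\le K$, and $|g^{[N]}|\ge\lambda^{\kappa+4}$ on $\mathbb B(z_0,\lambda^{n+2})$.*

*Proof.* Put $D=3K+n+2$, $r=\lambda^{1/(3ND)}$, $\delta=\lambda^{2\kappa+8}$ and $x_0=\operatorname{Re}z_0$. For a large fixed $\omega$, the function $\nu=|T^\omega_{x_0}h|^{1/Q}$ is within $\delta$ of $\mu$ on $\Omega=\mathbb B(x_0,4r)$. Apply Fact 3.2.1(2) to the weight $(\kappa+2)\log(\nu^2+\delta^2)$. Write the resulting function as $P_1+iP_2$ with $P_1,P_2$ symmetric. One of the two, call it $P$, satisfies
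$$|P(z_0)|\ge c\lambda^{\kappa+2},\qquad\|P/(\mu+\delta)^{\kappa+2}\|_{L^2(\Omega)}\le C.$$

By Lemma 3.1.1, $\mu\le C\lambda$ on $\mathbb B(z_0,\lambda)$. So $|\nabla P|\le C\lambda^{\kappa+1-n}$ on $\mathbb B(z_0,\lambda/2)$, and $|P|\ge c\lambda^{\kappa+2}$ on $\mathbb B(z_0,\lambda^{n+2})$. On this last ball we also have
$$|P^{[N]}-P|\le Cr^{-n}(|y|/r)^{L+1}\le C\lambda^{\kappa+3}.$$

Let $K'$ be as in Proposition 3.2.5, and let $\phi$ equal $1$ within distance $r/2$ of $x_0$. Apply Proposition 3.2.4 with $\ell=K'$, with $\epsilon=1$, and with $\kappa+1$ in place of $\kappa$. We obtain $w\in H^{K'}_{\kappa+1}$ with
$$\|w\|_{K,\kappa+1}\le C\lambda^{-1/3},\qquad\|w-\phi P\|_{C^K}\le C\lambda^{\kappa+3}.$$
Choose $g'\in H_\kappa$ with $\|g'-w\|_{K,\kappa}\le\lambda^{\kappa+3}$. Then $g=\lambda g'$ has the required properties for small $\lambda$. ∎

*Proof of Theorem 3.0.1.* Fix $N$. For each small $\lambda$, cover $Z(N,\lambda)$ by $O(\lambda^{-2n(n+2)})$ balls of radius $\lambda^{n+2}$ centred in it. Apply Lemma 3.3.1 at each centre, with $K=K(\lambda)$ tending to infinity slowly enough. Multiply the resulting functions by $\lambda^{2n(n+2)+1}$.

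This gives a countable family $\Gamma_N$ that is absolutely summable in $H_\kappa$. For small $\lambda$ and every $z\in Z(N,\lambda)$, some $g\in\Gamma_N$ has $|g^{[N]}(z)|\ge\lambda^{\kappa+c_2}$. Choose $\gamma_N>0$ so small that the union of the families $\gamma_N\Gamma_N$ is still absolutely summable.

Put $p=2n(\kappa+c_2+2)+1$, and define
$$G_i=\sum_N\sum_{g\in\Gamma_N}\xi_{i,N,g}\,\gamma_Ng\ \in H_\kappa\qquad(1\le i\le p),$$
where the $\xi_{i,N,g}$ are independent random variables, uniform on $[-1,1]$.

Fix $z\in Z(N,\lambda)$ and condition on all coefficients except those of one suitable $g$. The probability that $|G_i^{[N]}(z)|\le\lambda^{\kappa+c_2+1}$ for all $i$ is then at most $(\lambda/\gamma_N)^p$. The set $Z(N,\lambda)$ has a $\lambda^{\kappa+c_2+2}$-net with $O(\lambda^{1-p})$ points. By the Borel–Cantelli lemma we can therefore choose the $G_i$ so that, for every $N$ and all sufficiently small $\lambda$, this event occurs at no point of the net.

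The functions $G_i^{[N]}$ are Lipschitz, and they differ from $\tilde G_i$ by $O(\lambda^{\kappa+c_2+2})$ on $Z(N,\lambda)$. Hence
$$\max_i|\tilde G_i|\ge\tfrac12\lambda^{k+c_0}\quad\text{on }Z(N,\lambda)\text{ for small }\lambda.$$

Let $J$ be generated by the $G_i$ and the $h_l^k$. With $g$ running over these generators, we have for all $N$ and $|y|\le1$
$$|\tilde g|\le C_N(\mu^k+|y|^N),\qquad\mu^{k+c_0}\le C_N\Big(\sum_g|\tilde g|+|y|^N\Big).$$
The first inequality follows from Lemma 3.1.3. The second is trivial where $\mu\le2|y|^N$. Where $\mu$ is bounded below, it follows from the presence of the $h_l^k$. The remaining points lie in the sets $Z(N,\lambda)$ with $\lambda$ small.

Raise both inequalities to the power $Q$ and apply Theorem 2.0.1(1). For every test ring $W$,
$$(h)^{k+c_0}W\subset J^QW\subset(h)^kW.$$
Since $f_s^{Q/a}$ is one of the $h_l$, the left inclusion gives $f_s^{Q/q}\in J^QW$, and so $f_s\in J^qW$. The right inclusion and Corollary 2.3.3 give (2). ∎

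## 4 The flat dimension of modules

We now combine the two previous sections to prove the upper bound for the torus. The general case follows by localization.

**Theorem 4.0.1.** $\operatorname{wdim}A\le2n+4$.

### 4.1 Stable valuations

**Definition 4.1.1.** A real valuation $v$ on $A$ is *stable* if $v(\partial_iu)\ge v(u)-1$ for all $u\in A$ and all $i$.

Put $c_1=c_0+1$.

**Lemma 4.1.2.** *Let $v$ be stable, let $I$ be finitely generated with $v(I)<\infty$, and let $q\ge1$ be an integer. There is a finitely generated ideal $J$ with $IW\subset J^qW$ for all test rings $W$ and*
$$v(I)/q-c_1\le v(J)\le v(I)/q.$$

*Proof.* Put $k=\lfloor v(I)/q\rfloor-c_0$. If $k\le0$, take $J=A$. Otherwise $a=q(k+c_0)\le v(I)$, so $v(\partial^\alpha f_s)\ge a-|\alpha|$. Theorem 3.0.1 gives $J$ with $v(J)\ge k$. The upper bound follows from Corollary 2.3.3. ∎

**Lemma 4.1.3.** *Let $A\to V$ be stable, and let $l,q\ge1$ be integers. Let $I$ be finitely generated with $v(I)\le q^l$, and let $f\in I$ satisfy $v(f)=v(I)$. There is a controlled chart $(B,e)$ in some $A[1/g]$ such that:*

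1. *$f$ divides $g$, and $v(g)<\infty$;*
2. *$B$ contains $I/f$ and maps into $V$;*
3. *$v(e)\le Cq$.*

*The constant $C$ and the exponents of the chart depend only on $n$ and $l$.*

*Proof.* For $l=1$ take $(A[I/f],f)$. For $l>1$, let $J$ be as in Lemma 4.1.2, so that $v(J)\le q^{l-1}$. Choose $f'\in J$ with $v(f')=v(J)$, and let $(B,e)$ be a chart for $J$ and $f'$, given by induction.

The elements of $I/f'^q$ lie in $B_W$ for all $W$. Proposition 2.3.2(2), with $u_0=f/f'^q$, shows that $(B[I/f],\,e^{C+1}f/f'^q)$ is controlled. Finally, $v(f/f'^q)\le c_1q$. ∎

**Proposition 4.1.4.** *Let $i\ge n+3$. There is $C=C(n,i)$ with the following property. Let $A\to V$ be stable, let $\pi\in V$ have $v(\pi)=K$ with $1\le K<\infty$, and let $Y\subset V/\pi$ be an $A$-submodule generated by $m\geq1$ elements. Then for every $A$-module $E$, the image of*
$$\operatorname{Tor}^A_i(Y,E)\longrightarrow\operatorname{Tor}^A_i(V/\pi,E)$$
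*is killed by every element of $V$ of valuation at least $C(m^2K)^{1/(2n+2)}$.*

*Proof.* We distinguish two cases.

*Case 1: $v$ takes only the values $0$ and $\infty$ on $A$.* Let $\mathfrak p=\{u\in A: v(u)=\infty\}$. This prime ideal is closed under the $\partial_j$, and $V/\pi$ is a vector space over its residue field. It suffices to show that $\operatorname{Tor}_i^A(A/\mathfrak p,E)=0$.

Let $g_{(0)}$ be a finite sequence in $\mathfrak p$. Apply Theorem 3.0.1 with $k=1$ and $q=N_0^2$, and then Proposition 2.2.2(1). This gives a finite sequence $g_{(1)}$ in $\mathfrak p$ with $(g_{(0)})\subset(g_{(1)}^{N_0})$. Iterating, we get chain maps
$$\operatorname{Kos}(g_{(s)})\to\operatorname{Kos}(g_{(s+1)}^{N_0})\to\operatorname{Kos}(g_{(s+1)})\qquad(s\ge0).$$
By Proposition 2.2.2(2), their colimit is a flat resolution of $A/I'$, where $I'=\bigcup_s(g_{(s)})\subset\mathfrak p$. By Proposition 2.2.2(3), $\operatorname{Tor}_i^A(A/I',E)=0$. The map $A/(g_{(0)})\to A/\mathfrak p$ factors through $A/I'$, and $A/\mathfrak p$ is the filtered colimit of the modules $A/(g_{(0)})$. This settles Case 1.

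*Case 2: $v$ takes a finite positive value on $A$.* Repeated use of Lemma 4.1.2 with $q=2$ produces an element of $A$ with value in $(0,2c_1]$. A suitable power $d$ of this element satisfies $K\le v(d)\le K+2c_1$, so $dY=0$. A given class in $\operatorname{Tor}_i^A(Y,E)$ therefore comes from a finitely presented module $Y'\to Y$ with $m$ generators and $dY'=0$.

Let $I_p$ be the ideal of $p\times p$ minors of a presentation matrix of $Y'$, for $1\le p\le m$. Since $dY'=0$, we have $d^p\in I_p$, and so $v(I_p)\le p(K+2c_1)$. Perform Gaussian elimination over $V$, always choosing a pivot of least valuation. After reordering rows and columns, the leading principal minors $\Delta_p$ then satisfy $v(\Delta_p)=v(I_p)$.

Apply Lemma 4.1.3 to $I=I_1\cdots I_m$ and $f=\Delta_1\cdots\Delta_m$, with $l=2n+2$ and $q$ of order $(m^2K)^{1/l}$. The resulting chart $(B,e)$ contains each $I_p/\Delta_p$. The multipliers in the $p$-th step of the elimination lie in $I_p/\Delta_p$, so the elimination can be carried out over $B$. Thus
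$$Y'\otimes_AB\cong\bigoplus_{p=1}^mB/b_pB,\qquad b_p=\Delta_p/\Delta_{p-1},\quad\Delta_0=1.$$
The $b_p$ are invertible in $A[1/g]$, so they are nonzerodivisors in $B$. By Proposition 2.3.2(3), a bounded power of $e$ kills $\operatorname{Tor}_i^A(Y'\otimes_AB,E)$. The map $Y'\to V/\pi$ factors through a $B$-linear map out of $Y'\otimes_AB$, and $v(e)\le Cq$. ∎

### 4.2 Modules with connection

A *module with connection* is an $A$-module $F$ with commuting operators $\partial_1,\dots,\partial_n$ that satisfy the Leibniz rule.

**Proposition 4.2.1.** *Let $F$ be a module with connection. Let $V$ be any rank one valuation ring over $A$, with maximal ideal $\mathfrak m$, and let $0\ne\pi\in\mathfrak m$. Then $\mathfrak m$ kills $\operatorname{Tor}_i^A(V/\pi,F)$ for $i\ge n+3$.*

*Proof.* A class $\xi$ comes from a submodule of $V/\pi$ generated by finitely many elements, say $m$. Fix a large integer $K$, and normalize $v$ so that $v(\pi)=K$.

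Extend $V$ as follows. Adjoin $\epsilon$ with $\epsilon^K=\pi$, adjoin indeterminates $t_1,\dots,t_n$ with the Gauss valuation, and complete. The resulting valuation ring $V'$ is faithfully flat over $V$. Besides the given map $\iota_0:A\to V'$, there is the homomorphism
$$\iota_1(u)=\sum_\alpha\iota_0(\partial^\alpha u)\frac{(\epsilon t)^\alpha}{\alpha!}.$$
It satisfies $v(\iota_1u)=\min_\alpha\big(v(\iota_0\partial^\alpha u)+|\alpha|\big)$, so $\iota_1$ is stable.

Put $\mathcal P=A[\tau_1,\dots,\tau_n]/(\tau_1^K,\dots,\tau_n^K)$. Then $V'/\pi$ is a $\mathcal P$-algebra via $\iota_0$ and $\tau\mapsto\epsilon t$. Modulo $\pi$, the maps $\iota_0$ and $\iota_1$ factor through $\mathcal P$, as the inclusion $A\subset\mathcal P$ and as its composite with the automorphism $\exp(\tau\cdot\partial)$. So $\mathcal P$ is free of rank $K^n$ over $A$ for both structures.

The connection gives a compatible automorphism $\exp(\tau\cdot\partial)$ of $\mathcal P\otimes_AF$. Hence the two base changes of $F$ to $\mathcal P$ are isomorphic. For every $\mathcal P$-module $Y$ we obtain a natural isomorphism
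$$\operatorname{Tor}^A_i(Y_{\iota_0},F)\cong\operatorname{Tor}_i^A(Y_{\iota_1},F),$$
where the subscript indicates the $A$-module structure. For $Y=V'/\pi$ this isomorphism is $V'$-linear.

Now let $Y\subset V'/\pi$ be the $\mathcal P$-submodule generated by our $m$ elements. The image $\xi'$ of $\xi$ in $\operatorname{Tor}_i^A((V'/\pi)_{\iota_0},F)$ comes from $Y$, and $Y_{\iota_1}$ is generated by $mK^n$ elements. By Proposition 4.1.4, $\xi'$ is killed by all elements of valuation at least
$$C(m^2K^{2n+1})^{1/(2n+2)}=C\Big(\frac{m^2}{K}\Big)^{1/(2n+2)}v(\pi).$$
By faithful flatness, $\xi$ is killed by all elements of $V$ of at least this valuation. Since $m$ does not depend on $K$, we may let $K\to\infty$. ∎

**Corollary 4.2.2.** *Let $F$ be a module with connection, and let $W$ be any valuation ring over $A$. Then $\operatorname{Tor}^A_i(W,F)=0$ for $i\ge n+3$.*

*Proof.* If $W=\kappa$ is a field, apply Proposition 4.2.1 to $V=\kappa[[\epsilon]]$ and $\pi=\epsilon^2$. It says that $\epsilon$ kills $\operatorname{Tor}_i^A(\kappa,F)\otimes_\kappa\kappa[\epsilon]/\epsilon^2$, so this module is zero.

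In general, suppose $0\ne\xi\in H=\operatorname{Tor}_i^A(W,F)$. After localizing $W$, we may assume that the radical of the annihilator of $\xi$ is the maximal ideal $\mathfrak m$. Since $\operatorname{wdim}W\le1$, the module $H/\mathfrak mH$ embeds in $\operatorname{Tor}_i^A(W/\mathfrak m,F)=0$. So $H=\mathfrak m^2H$, and we can write $\xi=t^2\zeta$ with $0\ne t\in\mathfrak m$. Moreover $t^N\zeta=0$ for some $N$.

Put $\mathfrak q=\sqrt{tW}$ and $V=W_{\mathfrak q}/\bigcap_kt^kW_{\mathfrak q}$. This is a rank one valuation ring with $V/t^N=W_{\mathfrak q}/t^N$. The module $\operatorname{Tor}^A_{i+1}(V/t^N,F)$ maps onto the $t^N$-torsion of $H_{\mathfrak q}$. By Proposition 4.2.1, $st\zeta=0$ for some $s\notin\mathfrak q$. But $s$ divides $t$, so $\xi=0$. This is a contradiction. ∎

### 4.3 The proof of the upper bound

*Proof of Theorem 4.0.1.* Let $F$ be a module with connection, and let $N$ be a module over a test ring $W$. By Corollary 4.2.2 and $\operatorname{wdim}W\le1$, we have $\operatorname{Tor}_j^A(N,F)=0$ for $j\ge n+4$. Apply Theorem 2.0.1(3) with $X=F$ and $e=\mathrm{id}$. It shows that $F$ has flat dimension at most $2n+4$.

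Now let $E$ be any module, and let $\mathcal D$ be the ring of differential operators on $\mathbb T$. Then $\mathcal D\otimes_AE=\bigoplus_\alpha\partial^\alpha\otimes E$ is a module with connection. Taking the commutator with the $j$-th local coordinate is an $A$-bimodule endomorphism of $\mathcal D$, and it acts on the monomials $\partial^\alpha$ as formal differentiation in $\partial_j$. The polynomial Poincaré lemma therefore gives an exact sequence of $A$-modules
$$0\to E\to\mathcal D\otimes_AE\to(\mathcal D\otimes_AE)\otimes\Lambda^1\mathbb R^n\to\dots\to(\mathcal D\otimes_AE)\otimes\Lambda^n\mathbb R^n\to0.$$
The kernel of a surjection between modules of flat dimension at most $2n+4$ again has flat dimension at most $2n+4$. Working from the right, we reach $E$. ∎

*Proof of the upper bound in Theorem 1.1.1.* Let $U$ be an open subset of a manifold. Every smooth function on $U$ is a quotient of two global functions whose denominator has no zero on $U$ [MR91, Ch. I]. So $C^\infty(U)$ is a localization of the ring of global functions, and localization does not increase weak dimension.

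Cover $M$ by $n+1$ open sets $U_i$, each a countable disjoint union of coordinate domains. Each $U_i$ is diffeomorphic to an open subset of $\mathbb T$. For a subordinate partition of unity $(\phi_i)$ we have $C^\infty(M)[1/\phi_i]=C^\infty(U_i)[1/\phi_i]$, which is a localization of $A$. The $\phi_i$ generate the unit ideal, so $\operatorname{wdim}C^\infty(M)\le\operatorname{wdim}A$. ∎

## 5 Consequences for derived $C^\infty$-geometry

Throughout this section, $M$ is a nonempty manifold of dimension $n\ge1$. The theorem says in particular that every smooth map to $M$ has Tor-dimension at most $2n+4$. We first extend it to the other local models used in [Ste23].

**Proposition 5.0.1.** *Let $Z\subset M$ be closed, and let $\mathfrak m^\infty_Z$ be the ideal of functions flat on $Z$. The ring $C^\infty(M)/\mathfrak m_Z^\infty$ of Whitney functions has weak dimension at most $\operatorname{wdim}C^\infty(M)$. The bound $2n+4$ also holds for the ring of germs at a point of $M$, and for the ring of smooth functions on an $n$-manifold with corners.*

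*Proof.* By Tougeron's lemma [Tou72; Ste23, §4], any finite family $g_s\in\mathfrak m^\infty_Z$ can be written $g_s=\varphi g_s'$, with $\varphi,g_s'\in\mathfrak m_Z^\infty$ and $\varphi>0$ off $Z$. So $\mathfrak m_Z^\infty$ is idempotent. It is also flat, because a relation $\sum a_sg_s=0$ implies $\sum a_sg_s'=0$.

Hence the quotient ring $R$ satisfies $R\otimes^L_{C^\infty(M)}R\simeq R$, and Tor over $R$ agrees with Tor over $C^\infty(M)$. The ring of germs is a localization of $C^\infty(M)$. Functions on a manifold with corners are Whitney functions on a closed subset of a manifold of the same dimension. ∎

The next statement replaces the flatness that fails by [Zen26a, Zen26b]. We write $\otimes^\infty$ for pushouts of simplicial $C^\infty$-rings.

**Corollary 5.0.2.** *Let $B$ and $B'$ be simplicial $C^\infty$-rings that are $s$-truncated and $s'$-truncated. Suppose $\pi_0B$ and $\pi_0B'$ are generated as $C^\infty$-rings by $p$ and $p'$ elements. Then $B\otimes^\infty B'$ is $(s+s'+2p+2p'+8)$-truncated. For any maps $B\leftarrow C^\infty(M)\to B'$, the pushout $B\otimes^\infty_{C^\infty(M)}B'$ is also truncated.*

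*Proof.* Pushouts along effective epimorphisms are derived tensor products [Ste23, §3.1]. So the underlying algebra of $B\otimes^\infty B'$ is
$$B\otimes^L_{C^\infty(\mathbb R^p)}C^\infty(\mathbb R^{p+p'})\otimes^L_{C^\infty(\mathbb R^{p'})}B'.$$
Apply Theorem 1.1.1 to each of the two tensor products. Since $C^\infty(M)\otimes^\infty C^\infty(M)\simeq C^\infty(M\times M)$ [Ste23, §3.1], the pushout over $C^\infty(M)$ is $(B\otimes^\infty B')\otimes^L_{C^\infty(M\times M)}C^\infty(M)$. Apply the theorem once more. ∎

For projective resolutions, the answer depends on set theory.

**Corollary 5.0.3.** *The global dimension of $C^\infty(M)$ is finite if and only if $2^{\aleph_0}<\aleph_\omega$. If $2^{\aleph_0}=\aleph_k$ with $k$ finite, it is at most $2n+k+5$.*

*Proof.* Suppose every ideal of a ring is generated by $\aleph_k$ elements. Then its global dimension exceeds its weak dimension by at most $k+1$ [Oso68]. This gives the bound.

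Conversely, if $2^{\aleph_0}\ge\aleph_\omega$, then $R=\mathbb R^{\mathbb N}$ has infinite global dimension [Oso70]. Let $U\subset M$ be a countably infinite disjoint union of balls. Then $R$ is a ring retract of $C^\infty(U)$, and $C^\infty(U)$ is flat over $R$ because $R$ is von Neumann regular. Base change to $C^\infty(U)$ and back shows that the global dimension of $R$ is at most that of $C^\infty(U)$. The latter ring is a localization of $C^\infty(M)$. ∎

## Appendix A. The lower bound

The construction starts from modules that need more and more syzygies, as do the examples of [Zen26a].

**Lemma A.0.1.** *Let $R$ be a regular local ring of dimension $d\ge3$, and let $\Lambda$ be a faithfully flat $R$-algebra. Then $\Pi=\prod_{k\ge1}\Lambda$ has weak dimension at least $2d-2$.*

*Proof.* Let $x_1,\dots,x_d$ be regular parameters, and put $r_k=k+d-1$. Let $Z_k$ be the cokernel of the $r_k\times k$ matrix whose $s$-th column has the entries $x_1,\dots,x_d$ in rows $s,\dots,s+d-1$ and zeros elsewhere. This module needs $r_k$ generators. It has rank $d-1$ and depth $d-1$, and it is locally free off the closed point. Hence it is a $(d-1)$-th syzygy.

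By a theorem of Bruns [Bru76], a $(d-1)$-th syzygy of rank $d-1$ and finite projective dimension fits into an exact sequence
$$0\to Z_k\to R^{2d-3}\to R^{2d-5}\to\dots\to R^3\to R\to E_k\to0.$$
The ranks do not depend on $k$. Put
$$Z=\prod_k(Z_k\otimes\Lambda),\qquad E=\prod_k(E_k\otimes\Lambda),\qquad F=\prod_k\Lambda^{r_k}.$$
We get an exact sequence $0\to Z\to\Pi^{2d-3}\to\dots\to\Pi\to E\to0$. It follows that
$$\operatorname{Tor}^\Pi_{d-2}(E,F)=\operatorname{coker}\Big(Z\otimes_\Pi F\to\prod_k(Z_k\otimes\Lambda)^{r_k}\Big).$$
For an element of the image, the entries of the $k$-th component lie in a submodule whose number of generators is bounded independently of $k$. By faithful flatness, $Z_k\otimes\Lambda$ needs $r_k$ generators. So the cokernel is nonzero.

Let $S_i\subset\Pi$ be the set of sequences $(x_i^{N_k})_k$, with arbitrary exponents $N_k\geq0$. Localizing a product at $S_i$ inverts $x_i$ in each factor. The module $Z_k[1/x_i]$ is projective of rank $d-1$ over a Noetherian ring of dimension $d-1$. By Forster's theorem [For64], it is therefore a summand of a free module of rank $2d-2$.

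So after localizing at $S_i$, the sequence above is a resolution of $S_i^{-1}E$ by finitely generated projective modules. Its tensor product with $F$ is a product of exact sequences. Hence $S_i^{-1}\operatorname{Tor}^\Pi_q(E,F)=0$ for all $q\ge1$.

We may assume there is a largest $q$ with $\operatorname{Tor}_q^\Pi(E,F)\ne0$, and then $q\ge d-2$. A nonzero class in this module is killed by elements $X_i\in S_i$ with positive exponents, for $i=1,\dots,d$. The Koszul complex of $X_1,\dots,X_d$ on $F$ is a resolution of $F/(X)F$. Therefore
$$\operatorname{Tor}^\Pi_{q+d}(E,F/(X)F)=\{\xi\in\operatorname{Tor}^\Pi_q(E,F):X_1\xi=\dots=X_d\xi=0\}\ne0.\qquad∎$$

*Proof of the lower bound in Theorem 1.1.1.* Let $Y\subset\mathbb R^n$ consist of $0$ and the points $p_l=(1/l,0,\dots,0)$ for $l\ge1$. Let $\mathcal E$ be the ring of Whitney functions on $Y$. Taking Taylor series at the $p_l$ embeds $\mathcal E$ in $\ell^\infty[[x_1,\dots,x_n]]$.

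Put $\varphi=(e^{-l})_l\in\ell^\infty$. The point $p_l$ is at distance at least $c/l^2$ from the rest of $Y$, so Whitney's extension theorem gives $\varphi\,\ell^\infty[[x]]\subset\mathcal E$. Hence
$$\Lambda:=\mathcal E[1/\varphi]=\ell^\infty[[x]][1/\varphi].$$

The numbers $e^{-l^2}$ are transcendental and tend to $0$. So $x_0\mapsto(e^{-l^2})_l$ makes $\ell^\infty$ a torsion-free, hence flat, algebra over $O=\mathbb Q[x_0]_{(x_0)}$. Over a Noetherian ring, the completion of a flat module is flat. Thus $\Lambda$ is flat over $R=O[[x_1,\dots,x_n]]$, a regular local ring of dimension $n+1$. It is faithfully flat, because no power of $\varphi$ is a bounded multiple of $(e^{-l^2})_l$.

If $n=1$, the Koszul complex of $x_0,x_1$ shows that $\operatorname{wdim}\Lambda\ge2$. If $n\ge2$, Lemma A.0.1 gives $\operatorname{wdim}\prod_k\Lambda\ge2n$.

Both $\Lambda$ and $\prod_k\Lambda$ are localizations of $\prod_k\mathcal E$. The latter is the ring of Whitney functions on a closed subset of a countable disjoint union of copies of $\mathbb R^n$, and this disjoint union embeds in $M$ as an open subset. By Proposition 5.0.1 and localization, $\operatorname{wdim}C^\infty(M)\ge2n$. ∎
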